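# Regularity of singular schemes: from annihilators to exponential growth

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathcal Z\subset\mathbf P^n$ be defined, as a scheme, by forms of degree at most $d$. In general its Castelnuovo–Mumford regularity can be doubly exponential in $n$ ([MM], [BS], [BM]). If $\mathcal Z$ is smooth, the regularity is bounded linearly in $d$. This is proved in [BEL] in characteristic zero, and by Chardin [C] in any characteristic.

The linear bounds extend to local complete intersections with rational or log canonical singularities ([CU], [dFE]), and to those whose singular locus has dimension at most one ([C, 4.2]). One may hope that such restrictions only reflect the methods, which use Kodaira vanishing or the Jacobian ideal. In [C], Chardin raises the possibility that his hypothesis on singularities is unnecessary. He also asks for other annihilators of local cohomology whose degrees can be controlled.

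Our main result is that linear bounds fail by an exponential margin for normal local complete intersections, even when the equations are quadrics (Theorem 4.3).

**Theorem A.** *Let $k$ be an algebraically closed field, and let $d\ge2$ and $\ell$ be integers with $d^\ell\ge5$. There is an irreducible fourfold $X\subset\mathbf P^n_k$, with $n\le468\ell+38$, such that*

(1) *$X$ is a normal local complete intersection, and its singular locus is a plane,*

(2) *$X$ is defined, as a scheme, by forms of degree at most $d$,*

(3) *$\operatorname{reg}(X)\ge d^{\ell}-3$.*

By [C, 4.2], the singular locus cannot have smaller dimension, so there is no normal example of dimension less than four. On these varieties Kodaira vanishing also fails in an exponentially long range of degrees.

In the other direction, we use a Fitting ideal as an annihilator. It has controlled degree, and it detects the failure of the Cohen–Macaulay property instead of the failure of smoothness. It shows that this failure is the only source of doubly exponential growth (Theorem 4.1).

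**Theorem B.** *Let $I\subset R=k[X_0,\dots,X_n]$ be a homogeneous ideal of codimension $r$, with $1\le r\le n$, generated in degrees at most $d$. Assume that $\operatorname{Proj}(R/I)$ is Cohen–Macaulay of pure codimension $r$ outside a closed set of dimension $\varepsilon<n-r$. Set $e:=(r+1)d^{r+1}$. Then*
$$\operatorname{reg}(R/I)\le(n+1)(e-1)\quad\text{if }\varepsilon\le0,\qquad\operatorname{reg}(R/I)\le\big(2e^{\,n-\varepsilon}\big)^{2^{\varepsilon}}\quad\text{if }\varepsilon\ge1.$$

Together, the two theorems show that the largest regularity of an equidimensional local complete intersection defined in degree $d$ in $\mathbf P^n$ is $d^{\Theta(n)}$. For Cohen–Macaulay surfaces of fixed codimension $r\ge3$, the order of growth lies between $d^r$ and $d^{r+1}$ (Proposition 4.2). We do not determine the best constant in the exponent for local complete intersections, and we obtain nothing new on the Eisenbud–Goto conjecture for smooth varieties.

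The closest examples we know are those of [CD] and [CF]. There a radical or a component of a non-reduced curve has large regularity, but is not itself defined by the equations of low degree. The closest upper bound is due to Fall [F]. It is doubly exponential in the dimension of the *singular* locus.

Section 2 passes from annihilators to vanishing, following the strategy of [C]. Section 3 contains the two constructions behind Theorem A, and Section 4 the results on regularity.

## §1. Notations

The field $k$ is algebraically closed, of any characteristic. This is no restriction in Theorem B. We set $R:=k[X_0,\dots,X_n]$, and write $\mathfrak m$ for the irrelevant ideal of any positively graded $k$-algebra. For a finitely generated graded module $M$,
$$a_i(M):=\sup\{\mu\mid H^i_{\mathfrak m}(M)_\mu\ne0\},\qquad\operatorname{reg}(M):=\max_i\{a_i(M)+i\}.$$
These numbers are unchanged by restriction of scalars to a Noether normalization.

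If $\mathcal Z\subset\mathbf P^n$ has saturated ideal $I_{\mathcal Z}$, we set $\operatorname{reg}(\mathcal Z):=\operatorname{reg}(R/I_{\mathcal Z})$. Recall that $H^1_{\mathfrak m}(R/I_{\mathcal Z})_\mu$ is the cokernel of $R_\mu\to H^0(\mathcal O_{\mathcal Z}(\mu))$. We say that $\mathcal Z$ is *defined in degree $d$* if $\mathcal Z=\operatorname{Proj}(R/I)$ for an ideal $I$ generated in degrees at most $d$.

We denote by $\Sigma(\mathcal Z)$ the union of the non-Cohen–Macaulay locus of $\mathcal Z$ and of the components of non-maximal dimension. The empty set has dimension $-1$.

If $N$ is a module over a ring $B$, then $\mathfrak s_B(N)$ is the set of $\gamma\in B$ such that multiplication by $\gamma$ on $N$ factors through a finite free $B$-module. It is an ideal. For every ideal $\mathfrak a$, it maps into $\mathfrak s_{B/\mathfrak a}(N/\mathfrak aN)$.

## §2. Annihilators that factor through free modules

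The following lemma plays the role of [C, 2.3]. Because the annihilator is of a special kind, no hypothesis on Koszul homology is needed. This is what gives access to the low cohomology modules when $\Sigma(\mathcal Z)$ is large.

**Lemma 2.1.** *Let $B$ be a positively graded Cohen–Macaulay $k$-algebra and $N$ a finitely generated graded $B$-module. Let $\gamma\in\mathfrak s_B(N)$ be homogeneous and a non-zero-divisor on $B$. Then*
$$H^i_{\mathfrak m}(N)\to H^i_{\mathfrak m}(N/\gamma N)$$
*is injective for $i<\dim B$.*

**Proof.** Write multiplication by $\gamma$ as $N\xrightarrow{\alpha}L\xrightarrow{\beta}N$, with $L$ free. If $\gamma x=0$, then $\gamma\alpha(x)=0$, hence $\alpha(x)=0$. So $\gamma x\mapsto\alpha(x)$ is a well defined map $\gamma N\to L$, and its composition with $\beta$ is the inclusion $\gamma N\subset N$. As $H^i_{\mathfrak m}(L)=0$, the map $H^i_{\mathfrak m}(\gamma N)\to H^i_{\mathfrak m}(N)$ is zero. $\square$

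**Proposition 2.2.** *Let $A$ be a polynomial ring in $s$ variables and $M$ a finitely generated graded $A$-module, generated in degrees at most $\sigma$. Let $\gamma_1,\dots,\gamma_t\in\mathfrak s_A(M)$ be an $A$-regular sequence of forms of degree $e$. Then*

(i) *$a_i(M)\le a_i(M/(\gamma_1,\dots,\gamma_t)M)$ for $i\le s-t$,*

(ii) *$a_i(M)+i\le\sigma+(s-i)(e-1)$ for $s-t\le i\le s$.*

**Proof.** Set $A_j:=A/(\gamma_1,\dots,\gamma_j)$ and $M_j:=M\otimes_AA_j$. The ring $A_j$ is Cohen–Macaulay of dimension $s-j$. For $j<t$, the element $\gamma_{j+1}$ is a non-zero-divisor on $A_j$ and lies in $\mathfrak s_{A_j}(M_j)$. Lemma 2.1 therefore gives graded injections
$$H^i_{\mathfrak m}(M)\hookrightarrow H^i_{\mathfrak m}(M_j)\qquad\text{for }j\le t\text{ and }i\le s-j.$$
Taking $j=t$ gives (i).

For (ii), take $j=s-i$. The ring $A_j$ has dimension $i$, so $H^i_{\mathfrak m}$ is right exact on $A_j$-modules, and $a_i(A_j)=je-s$. Since $M_j$ is generated in degrees at most $\sigma$, we get $a_i(M_j)\le\sigma+je-s$. $\square$

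The next lemma is classical linear algebra; see [EG] for more general annihilation properties of minors.

**Lemma 2.3.** *Let $A$ be a domain and $\varphi:F_1\to F_0$ a map of finite free modules, of rank $\rho$, with cokernel $M$. Let $\mathfrak f$ be its ideal of $\rho\times\rho$ minors. Then $\mathfrak f\subseteq\mathfrak s_A(M)$. If $M_{\mathfrak q}$ is free for a prime $\mathfrak q$, then $\mathfrak f\not\subseteq\mathfrak q$.*

**Proof.** If $\rho=0$, then $\mathfrak f=A$ and $M$ is free. Otherwise let $\gamma=\det U$ be a non-zero minor of size $\rho$. After reordering the bases, the rank condition gives
$$\varphi=\begin{pmatrix}U&V\\W&WU^{-1}V\end{pmatrix}$$
over the fraction field. Set
$$\psi:=\begin{pmatrix}\operatorname{adj}U&0\\0&0\end{pmatrix}:F_0\to F_1.$$
Then $\varphi\psi\varphi=\gamma\varphi$. So $\gamma-\varphi\psi$ vanishes on the image of $\varphi$ and induces a map $M\to F_0$. Its composition with the projection $F_0\to M$ is multiplication by $\gamma$.

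If $M_{\mathfrak q}$ is free, its rank is $\operatorname{rank}F_0-\rho$. Hence $\varphi$ has rank $\rho$ over the residue field of $\mathfrak q$. $\square$

**Proposition 2.4.** *Let $I\subset R$ have codimension $r$, with $1\le r\le n$, and be generated by forms of degrees at most $d$. Set $\varepsilon:=\dim\Sigma(\operatorname{Proj}(R/I))$ and $e:=(r+1)d^{r+1}$. There is a subring $A\subset R$, generated by $n+1-r$ independent linear forms, such that*

(i) *$R/I$ is generated over $A$ in degrees at most $r(d-1)$,*

(ii) *$\mathfrak s_A(R/I)$ contains an $A$-regular sequence of $n-r-\varepsilon$ forms of degree $e$.*

**Proof.** Choose a regular sequence $g_1,\dots,g_r\in I_d$ and set $C:=R/(g_1,\dots,g_r)$. Let $A$ be generated by a linear system of parameters of $C$. Then $C$ is $A$-free of rank $d^r$, with a basis in degrees between $0$ and $r(d-1)$. This gives (i).

Let $I$ have generators of degrees $d_j\le d$. They give a free presentation over $A$,
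$$\bigoplus_jC[-d_j]\xrightarrow{\varphi}C\to M:=R/I\to0.$$
The entries of $\varphi$ have degrees at most $r(d-1)+d\le(r+1)d$, and its rank is at most $d^r$. So the ideal $\mathfrak f$ of Lemma 2.3 is generated by forms of degrees at most $e$.

Let $\mathfrak q\in\operatorname{Proj}A$ lie outside the image of $\Sigma$. For each prime $\mathfrak p$ of $R/I$ over $\mathfrak q$, the ring $M_{\mathfrak p}$ is Cohen–Macaulay of dimension $\dim A_{\mathfrak q}$. By the Auslander–Buchsbaum formula $M_{\mathfrak q}$ is free, so $\mathfrak f\not\subseteq\mathfrak q$.

Thus the forms of degree $e$ in $\mathfrak f$ define a subset of $\operatorname{Proj}A=\mathbf P^{n-r}$ of dimension at most $\varepsilon$. Any $n-r-\varepsilon$ general ones form a regular sequence. $\square$

## §3. Sparse embeddings and a family of local complete intersections

We first embed a projective space by forms of degree $d^\ell$, using a number of coordinates linear in $\ell$, so that the image is defined in degree $d$. Reaching large exponents by repeated powering is a familiar device in lower bounds (compare [MM]). Here it must be done in every chart at once, so that no extra component or singularity appears at infinity.

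Fix $d\ge2$, $\ell\ge1$ and $q\ge2$, and set
$$D:=d^\ell,\qquad S:=\{d^i,\ D-d^i\mid0\le i\le\ell\}.$$
Let $\mathcal A$ be the set of monomials $w_a^sw_c^{D-s}$ in variables $w_1,\dots,w_q$, with $a\ne c$ and $s\in S$. It contains $w_aw_c^{D-1}$ for all $a$ and $c$, including $a=c$, and
$$|\mathcal A|\le q+\ell q(q-1).$$

**Proposition 3.1.** *The monomials of $\mathcal A$ define a closed embedding $v:\mathbf P^{q-1}\to\mathbf P^{|\mathcal A|-1}$, whose image is defined in degree $d$.*

**Proof.** Write $T_{a,c}(s)$ for the coordinate corresponding to $w_a^sw_c^{D-s}$, and $T_c$ for the one corresponding to $w_c^D$. Thus $T_{a,c}(s)=T_{c,a}(D-s)$ and $T_{a,c}(0)=T_c$. Let $V$ be the scheme defined by the following equations, where $0\le i<\ell$, $s\in S$, and the indices $a,a',c$ in each equation are distinct:
$$T_{a,c}(d^{i+1})\,T_c^{d-1}=T_{a,c}(d^i)^d,\tag{1}$$
$$T_{a,c}(D-d^i)\,T_c^{d-1}=T_{a,c}(D-d^{i+1})\,T_{a,c}(d^i)^{d-1},\tag{2}$$
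$$T_{a,a'}(s)\,T_c=T_{a,c}(s)\,T_{a',c}(D-s).\tag{3}$$
They have degree at most $d$, and they hold for the monomials. So $v$ is a morphism to $V$.

If all the $T_c$ vanish at a point of $V$, then (1) shows that all the $T_{a,c}(d^i)$ vanish there, hence all the coordinates. So the open sets $V_c:=V\cap\{T_c\ne0\}$ cover $V$.

On $V_c$, put $T_c=1$ and $u_a:=T_{a,c}(1)$ for $a\ne c$. By (1), $T_{a,c}(d^i)=u_a^{d^i}$ for $0\le i\le\ell$. By (2) and descending induction on $i$, $T_{a,c}(D-d^i)=u_a^{D-d^i}$. By (3), the remaining coordinates are also monomials in the $u_a$. So the $u_a$ generate the ring of $V_c$.

Now $v^{-1}(V_c)$ is the chart $w_c\ne0$, and $v^*u_a=w_a/w_c$. These elements are algebraically independent and generate the ring of the chart. Hence $v$ is an isomorphism over $V_c$. $\square$

The varieties to be embedded are a codimension two variant of Sommese's counterexample to Kodaira vanishing, which is a hypersurface in a projective bundle over a line ([So]; see also [AJ]).

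Fix $b\ge4$. Give $\mathbf P^2$ the coordinates $x_0,x_1,x_2$, and $\mathbf P^{3b}$ the coordinates $z$ and $w_{ij}$, for $0\le i\le2$ and $1\le j\le b$. Let $Y\subset\mathbf P^2\times\mathbf P^{3b}$ be defined by
$$x_iw_{i'j}-x_{i'}w_{ij}=0\qquad\text{for all }i,i',j.\tag{4}$$
On $Y$ there are sections $y_j$ of $\mathcal O(-1,1)$ with $w_{ij}=x_iy_j$. The projection $\pi:Y\to\mathbf P^2$ is a $\mathbf P^b$-bundle with fiber coordinates $(z:y_1:\dots:y_b)$, and
$$\pi_*\mathcal O_Y(0,1)=\mathcal O\oplus\mathcal O(1)^b,\qquad\omega_Y=\mathcal O_Y(b-3,-b-1).$$
Let $\Pi\subset Y$ be the section $y=0$. It is the product of $\mathbf P^2$ with a point.

For $\beta\ge-b$, the sheaf $\mathcal O_Y(\alpha,\beta)$ has no higher direct images. Its direct image is $\mathcal O(\alpha)\otimes\operatorname{Sym}^\beta(\mathcal O\oplus\mathcal O(1)^b)$, which is zero if $\beta<0$. Hence, for $\beta\ge-b$ and $i>0$,
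$$H^i(\mathcal O_Y(\alpha,\beta))\ne0\iff i=2,\quad\alpha\le-3,\quad\beta\ge0.\tag{5}$$

Choose an integer $E\ge2$ invertible in $k$. Choose also a $3\times b$ matrix $(c_{ij})$ over $k$ whose minors of all sizes are non-zero, and set
$$P_i:=\sum_{j=1}^bc_{ij}y_j^E\in H^0(\mathcal O_Y(-E,E)).$$
Let $X\subset Y$ be defined by the $2\times2$ minors of
$$\begin{pmatrix}x_0^E&x_1^E&x_2^E\\P_0&P_1&P_2\end{pmatrix}.$$
The essential point is that these minors have degree zero on the first factor, and involve only pure powers on the second:
$$G_{ii'}:=x_i^EP_{i'}-x_{i'}^EP_i=\sum_j\big(c_{i'j}w_{ij}^E-c_{ij}w_{i'j}^E\big).\tag{6}$$

**Proposition 3.2.** *The scheme $X$ is an irreducible normal local complete intersection of dimension $b$. Its singular locus is $\Pi$.*

**Proof.** By symmetry we may work over the chart $x_0=1$, where $Y=\mathbf A^2\times\mathbf P^b$. There $G_{12}=x_1^EG_{02}-x_2^EG_{01}$, so $X$ is defined by the two equations
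$$G_{01}=P_1-x_1^EP_0,\qquad G_{02}=P_2-x_2^EP_0.$$

We claim that their differentials are independent at each point of $X-\Pi$. Suppose that $\lambda_1dG_{01}+\lambda_2dG_{02}=0$ at such a point, with $(\lambda_1,\lambda_2)\ne0$. Set
$$\lambda_0:=-\lambda_1x_1^E-\lambda_2x_2^E,\qquad K:=\{i\mid\lambda_i\ne0\},\qquad J:=\{j\mid y_j\ne0\}.$$
Both sets are non-empty. The partial derivatives in the $y_j$ give
$$\sum_i\lambda_ic_{ij}=0\qquad\text{for }j\in J.\tag{7}$$
Any three columns of $(c_{ij})$ are independent, so $|J|\le2$. The vector $(P_0,P_1,P_2)$ is a non-trivial combination of the columns indexed by $J$, hence is non-zero. It equals $P_0\cdot(1,x_1^E,x_2^E)$, so $P_0\ne0$.

The partial derivatives in $x_1$ and $x_2$ now give $\lambda_ix_i^{E-1}=0$ for $i=1,2$. It follows that $\lambda_0=0$ and that
$$P_i=\sum_{j\in J}c_{ij}y_j^E=0\qquad\text{for }i\in K.\tag{8}$$
By (7) and (8), the submatrix $(c_{ij})_{i\in K,\,j\in J}$ has both dependent rows and dependent columns. This is impossible, because it has maximal rank.

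So $X-\Pi$ is smooth of dimension $b$. Every component of $X$ has dimension at least $b>\dim\Pi$. Hence $X$ is a local complete intersection of pure dimension $b$. It is singular along $\Pi$, where the equations vanish to order $E\ge2$. As $\Pi$ has codimension $b-2\ge2$, Serre's criterion shows that $X$ is normal.

Finally, every fiber of $X\to\mathbf P^2$ is a cone with vertex on $\Pi$. So $X$ is connected, hence irreducible. $\square$

**Proposition 3.3.** *Let $D\ge E$ and $\mathcal L:=\mathcal O_Y(1,D)$.*

(i) *For $1\le m\le E-3$, the map $H^0(Y,\mathcal L^m)\to H^0(X,\mathcal L^m)$ is not surjective.*

(ii) *For $1\le m\le E-b$, one has $H^2(X,\omega_X\otimes\mathcal L^m)\ne0$.*

**Proof.** Since $X$ has codimension two in the smooth variety $Y$, its ideal has the Hilbert–Burch resolution
$$0\to\mathcal O_Y(-E,-E)\oplus\mathcal O_Y(E,-2E)\to\mathcal O_Y(0,-E)^3\to\mathcal I_{X/Y}\to0.$$
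Tensor it with $\mathcal L^m$. By (5), the middle term has no $H^2$. So $H^1(\mathcal I_{X/Y}\otimes\mathcal L^m)$ maps onto
$$H^2(\mathcal O_Y(m-E,mD-E)),$$
which is non-zero for $1\le m\le E-3$. As $H^1(Y,\mathcal L^m)=0$, this proves (i).

Dualizing gives the exact sequence
$$0\to\omega_Y\to\omega_Y(0,E)^3\to\omega_Y(E,E)\oplus\omega_Y(-E,2E)\to\omega_X\to0.$$
After tensoring with $\mathcal L^m$, where $m\ge1$, the first two terms have no higher cohomology by (5). So $H^2(\omega_X\otimes\mathcal L^m)$ has the direct summand
$$H^2(\mathcal O_Y(m+b-3-E,\ mD+2E-b-1)).$$
This is non-zero for $1\le m\le E-b$. $\square$

## §4. Castelnuovo–Mumford regularity

We use two known estimates, valid over any field. Let $J\subset R$ be generated by forms of degrees at most $e$, and set $\kappa:=\dim R/J$ and $c:=n+1-\kappa$.

(a) If $\kappa\le1$, then $\operatorname{reg}(R/J)\le(n+1)(e-1)$ ([Sj]; see also [CFN]).

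(b) If $\kappa\ge1$, then $\operatorname{reg}(R/J)\le\big(e^c+(e-1)c+1\big)^{2^{\kappa-1}}$ ([CS, §2]).

**Theorem 4.1.** *Let $I\subset R$ have codimension $r$, with $1\le r\le n$, and be generated by forms of degrees at most $d$. Let $\varepsilon$ be an integer with $\dim\Sigma(\operatorname{Proj}(R/I))\le\varepsilon<n-r$, and set $e:=(r+1)d^{r+1}$. Then*

(i) *$a_i(R/I)+i\le(n-\varepsilon)(e-1)$ for $i>\varepsilon$,*

(ii) *$\operatorname{reg}(R/I)\le(n+1)(e-1)$ if $\varepsilon\le0$,*

(iii) *$\operatorname{reg}(R/I)\le(2e^{\,n-\varepsilon})^{2^\varepsilon}$ if $\varepsilon\ge1$.*

**Proof.** Set $s:=n+1-r$ and $t:=n-r-\varepsilon$, so that $s-t=\varepsilon+1$. Proposition 2.4 provides a ring $A$ and a regular sequence $\gamma_1,\dots,\gamma_t\in\mathfrak s_A(R/I)$ of forms of degree $e$. For $\varepsilon<i\le s$, Proposition 2.2 (ii) gives
$$a_i(R/I)+i\le r(d-1)+(s-i)(e-1)\le(n-\varepsilon)(e-1).$$
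This proves (i), and also (ii) when $\varepsilon=-1$.

Set $J:=I+(\gamma_1,\dots,\gamma_t)$. This ideal is generated in degrees at most $e$. Since $R/I$ is a finite $A$-module of full support, $\dim R/J=\varepsilon+1$. Proposition 2.2 (i) gives
$$a_i(R/I)+i\le\operatorname{reg}(R/J)\qquad\text{for }i\le\varepsilon.$$
If $\varepsilon=0$, we conclude by (a). If $\varepsilon\ge1$, we conclude by (b) with $c=n-\varepsilon$, using $(e-1)c+1\le e^c$. $\square$

The examples of [MM] and [BS] show that a doubly exponential dependence on $\varepsilon$ cannot be avoided. For fixed $n$, the next result shows that (ii) is within a factor of order $d$ of the truth for surfaces, even for saturated ideals. As in [U], we place a module in the top layer of a thickened linear space.

**Proposition 4.2.** *For $r\ge3$ and $d\ge2$, there is a Cohen–Macaulay scheme $\mathcal Z\subset\mathbf P^{r+2}$, supported on a plane and defined in degree $d$, with*
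$$\operatorname{reg}(\mathcal Z)\ge\frac d4\binom{\lfloor d/2\rfloor+r-1}{r-1}-1.$$

**Proof.** Write $R=A[w_1,\dots,w_r]$ with $A=k[x_0,x_1,x_2]$. Set $a:=\lfloor d/2\rfloor$, $c:=d-a$ and $\Delta:=\binom{a+r-1}{r-1}$. Let $2h+1$ be the largest odd integer at most $\Delta$, and let $u$ be a column of $2h+1$ distinct monomials of degree $a$ in the $w_i$.

By [BE], the submaximal Pfaffians of a generic alternating matrix of odd size have codimension three. Specialize the entries to general linear combinations of $x_0^c,x_1^c,x_2^c$. We obtain an alternating matrix $\Phi$ of size $2h+1$ whose Pfaffian ideal $\mathfrak a\subset A$ has finite colength. Again by [BE], this ideal has the resolution
$$0\to A[-(2h+1)c]\to A[-(h+1)c]^{2h+1}\xrightarrow{\Phi}A[-hc]^{2h+1}\to\mathfrak a\to0.$$
In particular $A/\mathfrak a$ has top degree $(2h+1)c-3$.

Let $I$ be generated by $(w_1,\dots,w_r)^{a+1}$ and the entries of $\Phi u$. These have degrees at most $d$. As an $A$-module, $R/I$ is the direct sum of a free module and $\mathfrak a[hc-a]$. So $I$ is saturated, and $\mathcal Z:=\operatorname{Proj}(R/I)$ is finite and flat over $\mathbf P^2$, hence Cohen–Macaulay. Since $H^1_{\mathfrak m}(\mathfrak a)=A/\mathfrak a$,
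$$\operatorname{reg}(\mathcal Z)\ge a_1(R/I)+1=(h+1)c+a-2\ge\frac{d\Delta}4-1.\qquad\square$$

We now prove the main result. Theorem A is the case $b=4$.

**Theorem 4.3.** *Let $b\ge4$, $d\ge2$ and $\ell$ be integers with $d^\ell\ge5$. There is an irreducible normal variety $X\subset\mathbf P^n$ of dimension $b$, with*
$$n+1\le3(3b+1)(3b\ell+1),$$
*such that*

(i) *$X$ is a local complete intersection, and its singular locus is a plane,*

(ii) *$X$ is defined in degree $d$,*

(iii) *$H^1(\mathbf P^n,\mathcal I_X(m))\ne0$ for $1\le m\le d^\ell-4$, so that $\operatorname{reg}(X)\ge d^\ell-3$,*

(iv) *$H^2(X,\omega_X(m))\ne0$ for $1\le m\le d^\ell-b-1$.*

**Proof.** Set $D:=d^\ell$, and choose $E\in\{D-1,D\}$ invertible in $k$. Let $X\subset Y\subset\mathbf P^2\times\mathbf P^{3b}$ be as in Section 3. Proposition 3.1, with $q=3b+1$, gives an embedding
$$v:\mathbf P^{3b}\to\mathbf P^N,\qquad N+1\le(3b+1)(3b\ell+1).$$
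Compose $\mathrm{id}\times v$ with the Segre embedding $\mathbf P^2\times\mathbf P^N\subset\mathbf P^n$, where $n+1=3(N+1)$. Then $\mathcal O_{\mathbf P^n}(1)$ restricts to $\mathcal L=\mathcal O_Y(1,D)$, and $\Pi$ is embedded as a plane. Proposition 3.2 gives (i), together with irreducibility and normality.

For (ii), let $w$ run over all the coordinates of $\mathbf P^{3b}$, including $z$. Multiplying the equations (4) by all the $w^{D-1}$ does not change the subscheme they define. The products are forms of bidegree $(1,1)$ on $\mathbf P^2\times\mathbf P^N$, because $w_{ij}w^{D-1}\in\mathcal A$.

If $E=D$, then (6) shows that each $G_{ii'}$ is a linear form on $\mathbf P^N$. If $E=D-1$, the same holds for the products $wG_{ii'}$, which define the same subscheme.

So $X$ is the scheme-theoretic intersection of $\mathbf P^2\times v(\mathbf P^{3b})$ with a linear subspace of $\mathbf P^n$. This product is defined in degree $d$. Indeed, it is cut out by the Segre quadrics and by the equations of Proposition 3.1, each multiplied by all monomials in $x_0,x_1,x_2$ of its own degree. This proves (ii).

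The map $R_m\to H^0(\mathcal O_X(m))$ factors through $H^0(Y,\mathcal L^m)$. Since $E\ge d^\ell-1$, statements (iii) and (iv) follow from Proposition 3.3. $\square$

**Remark 4.4.** These varieties are smooth in codimension $b-3$, and their local embedding dimensions are at most $b+2$. For $b\ge6$ they are locally factorial, because a complete intersection that is regular in codimension three is factorial ([G, XI 3.14]). So none of these conditions restores a polynomial bound in $n$ and $d$.

For an ideal generated in degrees at most $d$ that defines a smooth complex variety, Ein, Hà and Lazarsfeld show that the ideal agrees with its saturation in degrees greater than $(n+1)(d-1)$ ([EHL, Theorem A]). Applying Proposition 3.1 to Sommese's hypersurfaces shows that this too fails exponentially for normal varieties.

**Corollary 4.5.** *Let $k=\mathbf C$, $d\ge2$ and $\ell\ge1$. There is an ideal $I\subset R$, with $n\le84\ell+13$, generated in degrees at most $d$, such that*

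(i) *$X':=\operatorname{Proj}(R/I)$ is a normal threefold, smooth outside a line, with only hypersurface singularities,*

(ii) *$I_t\ne(I_{X'})_t$ for $1\le t\le d^\ell-2$.*

**Proof.** Define $Y'\subset\mathbf P^1\times\mathbf P^6$ by (4), now with $i,i'\in\{0,1\}$ and $1\le j\le3$. Set $D:=d^\ell$ and $P:=y_1^D+y_2^D+y_3^D$, and let $X'\subset Y'$ be the divisor $P=0$. It is a locally trivial family over $\mathbf P^1$ of cones over a smooth plane curve.

Embed $\mathbf P^1\times\mathbf P^6$ as in the proof of 4.3, so that $n+1\le2(7+42\ell)$. The vertices of the cones form a line, which gives (i). Let $I$ be generated by the equations described in that proof, with the two forms $x_i^DP=\sum_jw_{ij}^D$ in place of the $G_{ii'}$.

The substitution $w_{ij}=x_iy_j$ gives a ring map $\theta:R\to k[x_0,x_1,y_1,y_2,y_3,z]$, and $\theta(I)\subseteq(x_0^D,x_1^D)$. Consider the linear forms on $\mathbf P^n$
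$$f:=x_0\sum_jw_{0j}w_{1j}^{D-1},\qquad g:=x_0z^D.$$
The form $f$ vanishes on $X'$, and
$$\theta(fg^{t-1})=x_0^{t+1}x_1^{D-1}z^{D(t-1)}P.$$
For $1\le t\le D-2$ this does not lie in $(x_0^D,x_1^D)$. So $fg^{t-1}$ belongs to $I_{X'}$ and not to $I$. $\square$
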